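# The balanced state of randomly connected spiking networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the balanced-state theory of van Vreeswijk and Sompolinsky for their network of binary neurons, for every mean in-degree $K\to\infty$, from arbitrarily sparse graphs to dense ones. Excitation and inhibition, each of order $\sqrt K$, cancel dynamically. The remaining inputs are Gaussian with a self-consistent covariance, and the neurons are asymptotically independent given the graph. The limit relaxes to a stationary state that is not frozen. If $K\gg\log^2N$, flipping one neuron has a macroscopic effect at every positive time, and we compute this effect. The mean-field limit is also proved for nonlinear Hawkes networks with an independent weight on each synapse. The main tool is a counting argument that proves Gaussianity of the inputs with no stability or smoothness assumption.

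## 1. Introduction

Erny [6], following [7, 14], studies spiking neurons whose potential jumps by $U_j/\sqrt N$ when neuron $j$ fires. The frozen weights $U_j$ are centered and do not depend on the receiving neuron. All neurons therefore share one input, and there is no quenched limit.

The standard model of strong frozen synapses in neuroscience is that of van Vreeswijk and Sompolinsky [19, 20]. Each neuron has its own random set of about $K$ excitatory and $K$ inhibitory inputs, of strength of order $K^{-1/2}$. Nothing is centered. Their theory makes four predictions.

1. The inputs of order $\sqrt K$ cancel without tuning, so the mean rates solve a linear equation.
2. The residual input is Gaussian, and the neurons are asynchronous and heterogeneous.
3. The network settles into a fluctuating stationary state.
4. The dynamics is chaotic, with infinite Lyapunov exponent.

**Previous results.**

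- The derivation in [20] is heuristic. Its independence assumption rests on a tree argument [5] that requires extreme dilution. Renart et al. [16] extended the theory, also heuristically, to $K\asymp N$. Farkhooi and Stannat [8] study the population activity of binary networks by martingale methods.
- Self-consistent Gaussian limits are proved in [2, 10, 9, 13, 3]. Universality and rates are treated in [4, 1, 18]. In these works the weights have mean $O(1/N)$, so no diverging input has to cancel.
- MacLaurin and Vilanova [11, 12] prove balanced limits for all-to-all networks with deterministic weights, up to the time at which local stability is lost. These networks have no frozen random connectivity. Quiñinao and Touboul [15] state a related conjecture and treat a one-dimensional case.

**What is new.** We treat frozen pairwise disorder and diverging mean inputs together. For the model of [19, 20] we prove all four predictions under explicit inequalities on the parameters (Theorems 3 and 4). To my knowledge this is the first proof. The discontinuous threshold is kept, no noise is added, and $K$ may diverge at any speed. For Hawkes networks we obtain a quenched limit when $U_j$ is replaced by independent weights $U_{ij}$, either centered or of excitatory and inhibitory types.

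**Scope.** Balance of the rates in the binary network is proved for all times. The Gaussian description is proved with $N\to\infty$ before $t\to\infty$. For general rate functions or weights in the balanced case we need a stability condition on an explicit planar ODE, which we verify when inhibition is fast enough.

## 2. Model and results

### The network

There are two populations $a\in\{E,I\}$, each of $N$ neurons. Let $1\le K=K_N\le N$ with $K\to\infty$. Neuron $i\in a$ has a left-continuous output $y_i(t)\ge0$ and an input
$$u_i(t)=\sqrt K\,h_a+\sum_jJ_{ij}\,y_j(t).$$
The weights are independent, and for $i\in a$, $j\in b$,
$$\mathbb EJ_{ij}=\frac{\sqrt K\,W_{ab}}N,\qquad \operatorname{Var}J_{ij}=\frac{G^N_{ab}}N,\qquad \mathbb E|J_{ij}-\mathbb EJ_{ij}|^3\le\frac C{N\sqrt K},\tag{W}$$
where $G^N_{ab}\to G_{ab}>0$. We assume (W) throughout.

The main example is the **random graph** $J_{ij}=W_{ab}B_{ij}/\sqrt K$. Here the $B_{ij}$ are i.i.d. Bernoulli$(K/N)$ and $K/N\to p\in[0,1)$, so that $G_{ab}=(1-p)W_{ab}^2$.

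Each neuron $i\in a$ has a Poisson clock of rate $\lambda_a$. Each ring is marked with a threshold $\xi$ drawn from a law $\nu_a$ on $\mathbb R$. Clocks, thresholds and weights are independent. At a ring at time $t$, the neuron makes the *decision* $s=\mathbf 1\{u_i(t)>\xi\}$. Put $\phi_a(u)=\nu_a((-\infty,u))$. We consider two output rules.

- **Binary.** The output is set to $s$. We put $\tau_a=1/\lambda_a$.
- **Hawkes.** The output jumps by $\beta_as$ and obeys $\dot y_i=-y_i/\tau_a$ between rings. We normalize $\beta_a\lambda_a\tau_a=1$. Spikes then have intensity $\lambda_a\phi_a(u_i(t))$, which may be any bounded, nondecreasing, left-continuous rate vanishing at $-\infty$.

The **van Vreeswijk–Sompolinsky network** is the binary network on the random graph with fixed thresholds, $\nu_a=\delta_{\theta_a}$.

Define
$$r^N_a(t)=\frac1N\sum_{i\in a}y_i(t),\qquad q^N_a(t,t')=\frac1N\sum_{i\in a}y_i(t)y_i(t'),$$
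$$m^N=\sqrt K\,(h+Wr^N),\qquad \Sigma^N=G^Nq^N,\qquad v^N(t)=\Sigma^N(t,t).$$
Initial outputs are deterministic and lie in a fixed finite subset of $[0,1]$, which is $\{0,1\}$ in the binary case. Their empirical law in population $a$ is $\pi_a^N$. We assume $\liminf\,(r_E^N(0)+r_I^N(0))>0$.

We also run $R$ *copies* of the network with the same weights. Their marked clocks are either independent or identical. A *site* $x=(t,\alpha)$ is a time $t$ in copy $\alpha$, and all the definitions above extend to sites.

The **Gaussian neuron** of type $a$ with parameters $(m,\Sigma,\pi)$ is a single neuron, in $R$ copies, with initial law $\pi_a$. Its input is a Gaussian process $X$ with mean $m_a$ and covariance $\Sigma_a$, independent of its initial values and marked clocks. We write $Y$ for its output and $\mathsf E_a^{m,\Sigma,\pi}$ for expectation.

An *observable with $k$ queries* is a measurable function $H(y,u)\in[0,1]$ of the output paths on $[0,T]$ and of $k$ indicators $\mathbf 1\{u(x_l)>\xi_l\}$. The levels $\xi_l$ are fixed, and the $x_l$ are fixed sites with times in $(0,T]$. Put $\langle H\rangle_a=N^{-1}\sum_{i\in a}H(y_i,u_i)$.

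"With overwhelming probability" (w.o.p.) means with probability $1-O(N^{-A})$ for every $A$. Almost sure statements hold under any coupling of the different $N$. Constants $c,C$ do not depend on $N$. We write $\mathbb P_J,\mathbb E_J$ for conditioning on the weights.

### Gaussian closure

**Theorem 1.** Fix $T,R,k$. There is $C$ such that every observable with $k$ queries satisfies, w.o.p.,
$$\bigl|\langle H\rangle_a-\mathsf E_a^{m^N,\Sigma^N,\pi^N}H\bigr|\le CK^{-1/32}.$$
The bound on the exceptional probability is uniform in $H$.

The parameters here are the random empirical ones. The mean $m^N$ may be of order $\sqrt K$ and may oscillate rapidly.

### The mean-field limit

The balance assumption is
$$W=\begin{pmatrix}w_{EE}&-w_{EI}\\ w_{IE}&-w_{II}\end{pmatrix},\qquad
\begin{gathered}w_{ab}>0,\quad \det W>0,\quad r^*:=-W^{-1}h\in(0,1)^2,\\ 0<h_I<w_{II}-w_{IE},\qquad \tau_I\le\tau_E.\end{gathered}\tag{A}$$
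It covers the standard parameters of [20]: $w_{EE}=w_{IE}=1$, $w_{EI}=2$, $w_{II}=1.8$, $\tau_I/\tau_E=0.9$ and $h=m_0(1,0.8)$, for every $m_0\in(0,1)$.

Let $Z$ be standard normal, with distribution function $\Phi$, and set $F_a(m,v)=\mathbb E\,\phi_a(m+\sqrt vZ)$. For $v>0$ this function is smooth, satisfies $\partial_mF_a>0$, and increases from $0$ to $1$. Hence
$$F_a(\mu_a(v),v)=r_a^*$$
defines a smooth function $\mu_a$. On the time scale $K^{-1/2}$, the mean input will follow the *fast system*
$$\dot m_a=\sum_bW_{ab}\,\tau_b^{-1}\bigl(F_b(m_b,v_b)-r_b^*\bigr).\tag{1}$$
Let $\mathcal V=\{Gr^*\}$ in the binary case, and $\mathcal V=\{Gq:(r_b^*)^2\le q_b\le1+\beta_b/2\}$ in the Hawkes case. The following condition excludes fast population oscillations.

**(S)** For each $v\in\mathcal V$, the only solution of (1) that is bounded on all of $\mathbb R$ is the equilibrium $\mu(v)$.

**Proposition 2.** Assume (A).

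1. On the random graph with fixed thresholds, (S) always holds.
2. For any $W,h,G,\nu,\beta$, (S) holds if $\tau_I/\tau_E$ is small enough.

**Theorem 3.** Consider a binary or Hawkes network with $\pi^N\to\pi$, in one of two cases.

- *Balanced:* (A) and (S) hold, and $r^N(0)=r^*+O(K^{-1/2})$.
- *Centered:* $W=0$ and $h=0$. In this case set $\mu\equiv0$.

Then the following hold for every $T$.

**(a)** There is a unique continuous solution with positive variances of
$$\Sigma_a(t,t')=\sum_bG_{ab}\,\mathsf E_b^{m,\Sigma,\pi}[Y(t)Y(t')],\qquad m_a(t)=\mu_a(\Sigma_a(t,t)).\tag{2}$$

**(b)** For every observable, $\langle H\rangle_a\to\mathsf E_a^{m,\Sigma,\pi}H$ almost surely. In the balanced case, also $\sup_{t\le T}|r^N(t)-r^*|=O(K^{-1/2})$ almost surely.

**(c)** (Quenched propagation of chaos.) The limiting input splits as $X=m_a+\zeta+\zeta'$, with $\zeta,\zeta'$ independent centered Gaussian processes and $\operatorname{Var}\zeta(t)>0$, so that the following holds. Choose $i_1,\dots,i_n$ independently and uniformly in populations $a_1,\dots,a_n$, and keep them fixed under $\mathbb E_J$. For observables $H_1,\dots,H_n$,
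$$\mathbb E_J\prod_lH_l(y_{i_l},u_{i_l})-\prod_l\mathbb E_JH_l(y_{i_l},u_{i_l})\longrightarrow0\quad\text{in }L^2.$$
Moreover, the variables $\mathbb E_JH_l(y_{i_l},u_{i_l})$ converge jointly in law to independent variables distributed as $\mathsf E_{a_l}^{m,\Sigma,\pi}[H_l\mid\zeta,Y(0)]$.

Thus the single Gaussian environment variable of [6] is replaced by an independent frozen Gaussian process for each neuron.

### The van Vreeswijk–Sompolinsky network

Put $v^*=Gr^*$, $z_a=\Phi^{-1}(r_a^*)$ and $\mathcal B=[0,2r_E^*]\times[0,2r_I^*]$. For $d\in\mathcal B$ define
$$\Gamma_a(d)=\frac1\pi\int_{1-(Gd)_a/(2v_a^*)}^1\frac{e^{-z_a^2/(1+\rho)}}{\sqrt{1-\rho^2}}\,d\rho .$$

**Theorem 4.** Consider the van Vreeswijk–Sompolinsky network under (A) alone.

**(a) Balance at all times.** There are $t_0,c,C$ such that, with probability at least $1-e^{-N}$ over the graph,
$$\mathbb P_J\bigl(|r^N(t)-r^*|>CK^{-1/2}\bigr)\le Ce^{-cN^{1/4}}$$
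for every $t\ge t_0$ and every initial state, even one depending on the graph. The same bound therefore holds under every stationary law.

**(b) Stationary state.** The equation
$$D_a(\ell)=\int_0^\ell\!\!\int_0^\infty\lambda_a^2e^{-\lambda_a(\ell-x+x')}\,\Gamma_a(D(x+x'))\,dx'\,dx\tag{3}$$
has a unique $\mathcal B$-valued solution $D^*$ with $\inf_{a,\ell>0}D^*_a(\ell)/(\ell\wedge1)>0$. Whether or not the initial state is balanced,
$$\lim_{t\to\infty}\limsup_{N\to\infty}\ \mathbb E\Bigl|\frac1N\sum_{i\in a}|y_i(t+\ell)-y_i(t)|-D_a^*(\ell)\Bigr|=0 .$$
In the same double limit, the empirical finite-dimensional distribution functions of $u_i(t+\cdot)$, $i\in a$, converge to those of a stationary Gaussian process. Its mean is $\theta_a+z_a\sqrt{v_a^*}$ and its covariance is $v_a^*-\frac12(GD^*(\ell))_a$.

As $\ell\to\infty$, $D^*(\ell)$ tends to the unique nonzero fixed point $d^*$ of $\Gamma$, and $0<d_a^*<2r_a^*(1-r_a^*)$.

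**(c) Chaos.** Run two copies with the same graph and the same clocks, both with $r^N(0)=r^*+O(K^{-1/2})$. Suppose they differ initially at $n_0$ neurons, where $1\le n_0=o(N)$ and $\log(N/n_0)=o(\sqrt K)$. Then
$$d_a^N(t)=\frac1N\sum_{i\in a}|y_i^1(t)-y_i^2(t)|$$
converges in probability, locally uniformly in $t$, to the unique solution $d^+$ of
$$\tau_a\dot d_a=-d_a+\Gamma_a(d),\qquad d(0)=0,\tag{4}$$
that is positive for $t>0$. It satisfies $|d^+(t)|\asymp t^2$ near $0$ and $d^+(t)\to d^*$ as $t\to\infty$.

By (a), the stationary variance of $r_a^N$ is $O(1/K)$. For $K\asymp N$, the mean covariance over pairs of neurons is therefore $O(1/N)$, as predicted in [16]. In (c), a single flip suffices when $K\gg\log^2N$.

## 3. Proof of Theorem 1

Once the whole history of decisions is prescribed, the rows of $J$ are tested independently. We sum over all histories, grouped by their values of $(m,\Sigma)$. Although $m$ can move at speed $\sqrt K$, only $e^{o(N)}$ groups are needed.

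Factorizing over rows and freezing the order parameter go back to the large-deviation proofs in [2, 13]. The normalization in Step 3 is in the spirit of Shtarkov's method in universal coding [17].

**Lemma 5.** Let $0<\delta\le1$, and let $X$ be a Gaussian vector in $\mathbb R^k$ whose coordinates have variance at least $c>0$. Let $U$ be either Gaussian or of the form $u+\sum_j\eta_jz_j$. In the second case $u,z_j$ are deterministic, the $\eta_j$ are independent centered real variables, and $\sum_j\mathbb E|\eta_j|^3|z_j|_\infty^3\le\delta$. Suppose the means and covariances of $U$ and $X$ differ entrywise by at most $\delta$. Then every product $O$ of half-lines satisfies
$$|\mathbb P(U\in O)-\mathbb P(X\in O)|\le Ck^3\delta^{1/4},$$
where $C$ depends only on $c$.

*Proof.* Take products of smooth steps of width $\varepsilon$ such that $f_-\le\mathbf 1_O\le f_+$. Their partial derivatives of order $l\le3$ are bounded by $C\varepsilon^{-l}$, and $\mathbb E(f_+-f_-)(X)\le Ck\varepsilon$.

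Replace the $\eta_j$ one at a time by Gaussians of equal variance (Lindeberg's method). By Taylor's formula, $\mathbb Ef_\pm$ changes by at most $Ck^3\varepsilon^{-3}\delta$. Linear interpolation of the Gaussian means and covariances changes it by at most $C(k\varepsilon^{-1}+k^2\varepsilon^{-2})\delta$. Take $\varepsilon=\delta^{1/4}$. ∎

**Step 1: the clocks.** Let $\omega_i$ consist of the initial values and marked clocks of neuron $i$ on $[0,T]$, in all copies. The $\omega_i$ are independent. Let $n_i$ be the number of rings in $\omega_i$, and $n_i(Q)$ the number in a time interval $Q$.

Set $\delta=K^{-1/4}$. Divide $[0,T]$ into $\lceil K^{3/4}\rceil$ intervals $Q$ of equal length $\Delta$. W.o.p., for every $Q$ and every copy $\alpha$,
$$\sum_j4^{n_j}\le CN,\qquad \sum_j(1+n_j)n_j(Q)\le CN\Delta,\qquad \sum_{j:\,n_j=0}y_j^\alpha(0)^2\ge cN.\tag{5}$$
All three bounds follow from Rosenthal's moment inequality. For the second, every moment of $(1+n_j)n_j(Q)$ is $O(\Delta)$. The failure probability is thus $O((N\Delta)^{-A})$ for every $A$, and $N\Delta\ge cN^{1/4}$.

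In Steps 2 and 3 we fix $\omega$ satisfying (5).

**Step 2: candidates and cells.** Neuron $i$ undergoes $k_i=n_i+k$ tests of the form "is $u_i(x)>\xi$?", one for each ring and each query. A *candidate* is any list of answers $s=(s_i)\in\prod_i\{0,1\}^{k_i}$. It determines outputs $y_j^s$ and parameters $\vartheta^s=(m^s,\Sigma^s)$ without reference to $J$.

For every candidate, $0\le y_j^s\le C(1+n_j)$. The oscillation of $y_j^s$ on $Q$ is at most $Cn_j(Q)+C(1+n_j)\Delta$. If $n_j=0$, then $y_j^s\ge c\,y_j(0)$. By (5), $\vartheta^s$ therefore belongs to the deterministic set $\Theta$ of measurable means and covariance kernels satisfying
$$\begin{gathered}|m_a|\le C\sqrt K,\qquad c\le\Sigma_a(x,x)\le C,\\ K^{-1/2}|m_a(x)-m_a(x')|+|\Sigma_a(x,z)-\Sigma_a(x',z)|\le C(|x-x'|+\Delta)\end{gathered}\tag{6}$$
for all sites $z$ and all $x,x'$ in the same copy.

Partition $\Theta$ into *cells* by rounding values to multiples of $\delta$. Round $m$ on the grid of mesh $\Delta$, and $\Sigma$ on a grid of mesh $\delta$. Since $\sqrt K\Delta\le C\delta$, each cell has diameter at most $C\delta$ in the uniform norm. The number $M$ of cells satisfies
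$$\log M\le CK^{3/4}\log K\le CNK^{-1/16}.\tag{7}$$
Choose a deterministic representative $\vartheta_{\mathcal C}$ in each cell $\mathcal C$.

**Step 3: summing over candidates.** Let $p_i^s$ be the law of the $k_i$ answers when neuron $i\in a$ is tested on the input
$$u_i^s=\sqrt Kh_a+\sum_jJ_{ij}y_j^s.$$
Here only row $i$ of $J$ is random. The input $u_i^s$ has mean $m_a^s$ and covariance $\Sigma_a^s$. By (W) and (5), its sum of third moments in Lemma 5 is at most $CK^{-1/2}$.

Let $g_i^{\mathcal C}$ be the law of the answers for a Gaussian input with parameters $\vartheta_{\mathcal C}$. If $\vartheta^s\in\mathcal C$, Lemma 5 gives, pointwise on $\{0,1\}^{k_i}$,
$$p_i^s\le g_i^{\mathcal C}+\varepsilon_i,\qquad \varepsilon_i=Ck_i^3K^{-1/16}.$$
Normalize the right side to the probability law $\tilde g_i^{\mathcal C}=(g_i^{\mathcal C}+\varepsilon_i)/(1+2^{k_i}\varepsilon_i)$. By (5),
$$\Lambda:=\sum_i2^{k_i}\varepsilon_i\le CNK^{-1/16}.$$

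Let $S$ be the true list of answers. If $S=s$, then for every $i$ the tests on $u_i^s$ return $s_i$. These events involve different rows of $J$. Hence, whenever $\vartheta^s\in\mathcal C$,
$$\mathbb P(S=s\mid\omega)\le\prod_ip_i^s(s_i)\le e^\Lambda\prod_i\tilde g_i^{\mathcal C}(s_i).\tag{8}$$

Given $\omega_i$, the observable of neuron $i$ is a function $H_i(S_i)\in[0,1]$. Write $\mathcal C(S)$ for the cell of $\vartheta^S=(m^N,\Sigma^N)$. Sum (8) within each cell and apply Hoeffding's inequality to the product measure:
$$\mathbb P\Bigl(\Bigl|\langle H\rangle_a-\frac1N\sum_{i\in a}\tilde g_i^{\mathcal C(S)}(H_i)\Bigr|>\varepsilon\ \Big|\ \omega\Bigr)\le2Me^{\Lambda-2N\varepsilon^2}.$$
Take $\varepsilon=CK^{-1/32}$ with $C$ large. By (7), the right side is at most $2\exp(-NK^{-1/16})$. Replacing $\tilde g_i$ by $g_i$ changes the average by at most $\Lambda/N$.

**Step 4: averaging the clocks.** For a fixed cell, the numbers $g_i^{\mathcal C}(H_i)\in[0,1]$ are functions of the independent $\omega_i$. Their average over $i\in a$ has expectation $\mathsf E_a^{\vartheta_{\mathcal C},\pi^N}H$. By Hoeffding's inequality and (7), w.o.p. the average is within $CK^{-1/32}$ of its expectation for all cells at once.

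Finally, apply Lemma 5 to the Gaussian neuron, conditionally on its marked clocks, and sum over the possible answers. If $n$ is its number of rings, then for $\vartheta\in\mathcal C$,
$$|\mathsf E_a^{\vartheta,\pi^N}H-\mathsf E_a^{\vartheta_{\mathcal C},\pi^N}H|\le C\,\mathbb E[2^{n+k}(n+k)^3]\,K^{-1/16}.$$
Taking $\vartheta=\vartheta^S$ completes the proof. ∎

## 4. Balance

Call a function $e$ on $[0,T]$ *$\varepsilon$-small* if $|e(t)-e(t')|\le\varepsilon(K^{-1/2}+|t-t'|)$ for all $t,t'$. Under both output rules,
$$r_a^N(t)=r_a^N(0)+\frac1{\tau_a}\int_0^t(\chi_a-r_a^N)\,dt'+e_a(t),\tag{9}$$
where $\chi_a=N^{-1}\sum_{i\in a}\phi_a(u_i)$ and $e_a$ is a martingale. Its jumps are at most $C/N$, and its predictable variation grows at rate at most $C/N$.

Freedman's inequality bounds the probability of a displacement $x$ by $2\exp(-x^2/(2V+2bx))$, where $V$ bounds the predictable variation and $b$ the jumps. Apply it on intervals of length $K^{-1/2}$ with $x=N^{-1/8}K^{-1/2}/4$. Uniformly in $J$ and in the initial state,
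$$\mathbb P_J(e_a\text{ is not }N^{-1/8}\text{-small})\le Ce^{-cN^{1/4}}.\tag{10}$$

Now apply Theorem 1 to $\mathbf 1\{u(t)>\xi\}$ and integrate against $dt\,\nu_a(d\xi)$. For every $A$,
$$\mathbb E\int_0^T\bigl(|\chi_a-F_a(m_a^N,v_a^N)|-CK^{-1/32}\bigr)_+dt=O(N^{-A}).$$
W.o.p. this integral is at most $1/N$. So there is a deterministic $\varepsilon_N\to0$ such that, w.o.p.,
$$\text{(9) also holds with }\chi_a=F_a(m_a^N,v_a^N)\text{ and an }\varepsilon_N\text{-small }e_a.\tag{11}$$

**Lemma 6.** Assume (A). There are $\eta,\varepsilon_0,t_0>0$ with the following property. Let $r\ge0$ satisfy (9) on $[0,T]$, with $r(0)\in[0,1]^2$, $\chi_a\in[0,1]$ and $\varepsilon_0$-small errors. Put $m=\sqrt K(h+Wr)$. Suppose that, for some $L$,
$$m_a\ge L\ \Rightarrow\ \chi_a\ge1-\eta,\qquad m_a\le-L\ \Rightarrow\ \chi_a\le\eta.\tag{12}$$
Then $|r-r^*|\le C_LK^{-1/2}$ on $[t_0,T]$. If $|r(0)-r^*|\le LK^{-1/2}$, this holds on $[0,T]$.

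*Proof.* We use the following observation. Suppose $z=z(0)+\int b+e$, where $e$ is $\min(1,\gamma/2)$-small and $b\operatorname{sgn}z\le-\gamma$ whenever $|z|\ge L'K^{-1/2}$. Going back to the last time at which $\pm z\le L'K^{-1/2}$, or to time $0$ if there is none, gives
$$|z(t)|\le(|z(0)|-\gamma t/2)_++(L'+1)K^{-1/2}.\tag{13}$$
The same argument gives $r_E\le1+2\eta$ when $\varepsilon_0$ is small.

First take $z=h_I+w_{IE}r_E-w_{II}r_I=m_I/\sqrt K$. With $\sigma=\tau_I/\tau_E\le1$, its drift $b$ satisfies
$$\tau_Ib=w_{IE}\bigl(\sigma\chi_E+(1-\sigma)r_E\bigr)+h_I-z-w_{II}\chi_I.$$
If $m_I\ge L$, this is at most $w_{IE}(1+2\eta)+h_I-w_{II}(1-\eta)$. If $m_I\le-L$, it is at least $h_I-w_{II}\eta$. By (A), for small $\eta$ the first bound is negative and the second positive. So (13) gives $|m_I|\le C_L$ after a time that does not depend on $L$.

Next, use the identity
$$w_{II}m_E=w_{EI}m_I-(\det W)\sqrt K\,(r_E-r_E^*).\tag{14}$$
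Once $m_I$ is bounded, $r_E-r_E^*\ge L'K^{-1/2}$ with $L'$ large forces $m_E\le-L$. The drift of $r_E$ is then at most $(\eta-r_E^*)/\tau_E<0$. On the other side it is at least $(1-\eta-r_E^*)/\tau_E>0$. Apply (13) to $r_E-r_E^*$. The bounds on $m_I$ and $r_E$ together control $r_I$.

If $|r(0)-r^*|\le LK^{-1/2}$, both applications of (13) give the bound from time $0$. ∎

**Proof of Theorem 4(a).** Fix a state $y\in\{0,1\}^{2N}$. The inputs $u_i$ are independent, with means $m_a$ and bounded variances. By Chebyshev's inequality, the probability that at least $\eta N$ of them deviate from their means by more than $L_1$ is at most $4^N(C/L_1^2)^{\eta N}$.

Sum over the $4^N$ states and take $L_1$ large. With probability at least $1-e^{-N}$ over the graph, (12) then holds in every state, with $L=L_1+\max_a|\theta_a|+1$. Apply Lemma 6 and (10) on $[t-t_0,t]$, using the Markov property at time $t-t_0$. ∎

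**Lemma 7.** Assume (A) and (S). W.o.p., $|r^N-r^*|\le CK^{-1/2}$ on $[t_0,T]$. Almost surely, $m^N(t)-\mu(v^N(t))\to0$ for all $t>t_0$. If $r^N(0)=r^*+O(K^{-1/2})$, one may take $t_0=0$.

*Proof.* By (6), $v^N$ stays in a compact subset of $(0,\infty)^2$. Hence $\chi_a=F_a(m_a^N,v_a^N)$ satisfies (12), and the first claim follows from (11) and Lemma 6.

By Borel–Cantelli, almost surely these estimates hold for every integer $T$ and all large $N$. Fix such an outcome and $t>t_0$, and put $\hat m^N(s)=m^N(t+s/\sqrt K)$. On each compact set of $s$ these functions are eventually bounded, by a constant independent of the set. By (11),
$$\hat m_a^N(s)-\hat m_a^N(s')=\int_{s'}^s\sum_b\frac{W_{ab}}{\tau_b}\bigl(F_b(\hat m_b^N,v_b^N)-r_b^N\bigr)+O\bigl(\varepsilon_N(1+|s-s'|)\bigr),$$
where $v^N,r^N$ are evaluated at the rescaled times.

Pass to a subsequence along which $v^N(t)\to v$. By (6), the rescaled $v^N$ tends to the constant $v$. Also $r^N\to r^*$. By Arzelà–Ascoli, a further subsequence of $\hat m^N$ converges to a solution of (1) that is bounded on $\mathbb R$. If $v\in\mathcal V$, then (S) gives $m^N(t)\to\mu(v)$, as required.

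It remains to check that $v\in\mathcal V$. In the binary case, $q^N(t,t)=r^N(t)\to r^*$. In the Hawkes case, $q^N_b(t,t)\ge r^N_b(t)^2$ by Jensen's inequality. Also, $y_j(t)$ is at most the output that starts from $1$ and accepts every ring. These dominating outputs are i.i.d., with mean $1$, variance at most $\beta_b/2$, and all moments finite. So almost surely $\limsup q_b^N(t,t)\le1+\beta_b/2$ for rational $t$, and by (6) for all $t$. ∎

## 5. Proof of Proposition 2

**Part 1.** For fixed thresholds, $\partial_mF_a=\mathcal U(F_a)/\sqrt{v_a}$, where $\mathcal U=\Phi'\circ\Phi^{-1}$. This function is positive on $(0,1)$, and it is concave because $\mathcal U'=-\Phi^{-1}$.

Put $\kappa_0=w_{IE}/w_{II}$ and $\kappa=\kappa_0\tau_I/\tau_E$, so that $\kappa\le\kappa_0<1$. The second equation of (1) reads
$$\frac{\tau_I}{w_{II}}\dot m_I=\kappa F_E+(1-\kappa)P-F_I,\qquad P=\frac{r_I^*-\kappa r_E^*}{1-\kappa}.$$
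Since $r_I^*=h_I/w_{II}+\kappa_0r_E^*$, assumption (A) gives
$$(1-\kappa)P\ge \frac{h_I}{w_{II}}>0,\qquad (1-\kappa)(1-P)\ge1-\frac{h_I}{w_{II}}-\kappa_0>0.$$
Thus $P\in(0,1)$. Using concavity twice,
$$\kappa\,\mathcal U(F_E)<\mathcal U\bigl(\kappa F_E+(1-\kappa)P\bigr)\le\mathcal U(F_I)+\frac{\tau_I}{w_{II}}\,\mathcal U'(F_I)\,\dot m_I.$$
The last term is the time derivative of a function of $m_I$. Let a bar denote the average over a periodic orbit, or the value at the equilibrium. We obtain $\overline{\mathcal U(F_I)}>\kappa\,\overline{\mathcal U(F_E)}$. The averaged divergence of (1) is therefore
$$\frac{w_{EE}\overline{\mathcal U(F_E)}}{\tau_E\sqrt{v_E}}-\frac{w_{II}\overline{\mathcal U(F_I)}}{\tau_I\sqrt{v_I}}<\frac{\overline{\mathcal U(F_E)}}{\tau_E}\Bigl(\frac{w_{EE}}{\sqrt{v_E}}-\frac{w_{IE}}{\sqrt{v_I}}\Bigr).$$
The right side is negative. Indeed, $v=Gq$ with $q_I>0$, and $\det W>0$ gives
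$$\frac{v_E}{w_{EE}^2}-\frac{v_I}{w_{IE}^2}=(1-p)\,q_I\Bigl(\frac{w_{EI}^2}{w_{EE}^2}-\frac{w_{II}^2}{w_{IE}^2}\Bigr)>0.$$

At the unique equilibrium the Jacobian has positive determinant and negative trace, so the equilibrium is a sink. By Poincaré's criterion, every periodic orbit is also asymptotically stable.

By the Poincaré–Bendixson theorem, the backward limit set of a solution bounded on $\mathbb R$ either contains the equilibrium or is a periodic orbit. By stability, the solution must then be that equilibrium or that periodic orbit.

Finally, a periodic orbit would enclose the sink. Points near the sink would then give solutions bounded on $\mathbb R$ that are neither constant nor periodic. So there is no periodic orbit, and (S) holds.

**Part 2.** Put $\hat m=m-\mu(v)$ and $g_a=F_a(m_a,v_a)-r_a^*$. Uniformly for $v$ in the compact set $\mathcal V$, we have $|g_a|\asymp|\hat m_a|\wedge1$. Let $\mathcal A$ be the closure of an orbit bounded on $\mathbb R$. It is compact and invariant. Let $A=\max_{\mathcal A}|\hat m_I|$.

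The function $z=w_{II}\hat m_E-w_{EI}\hat m_I$ satisfies $\dot z=-(\det W)g_E/\tau_E$. At a maximizer of $|z|$ on $\mathcal A$ we have $\dot z=0$, and so $\hat m_E=0$. Hence $|z|\le w_{EI}A$ and $|\hat m_E|\le2w_{EI}A/w_{II}$ throughout $\mathcal A$.

At a maximizer of $|\hat m_I|$ we have $\dot m_I=0$, that is, $w_{II}|g_I|=(\tau_I/\tau_E)w_{IE}|g_E|$. Therefore $A\wedge1\le C(\tau_I/\tau_E)(A\wedge1)$. For small $\tau_I/\tau_E$ this forces $A=0$, so $\mathcal A$ is the equilibrium. ∎

## 6. Proof of Theorem 3

We work with $R$ copies and read (2) with sites in place of times.

**Subsequential limits solve (2).** This step allows identical clocks and different initial states, provided that in the balanced case each copy starts balanced.

Almost surely, (5), (6) and Theorem 1 hold for all large $N$ and for any given countable family of observables. Include in the family $\min(y(x)y(x')/B,1)$, for rational sites and integers $B$. By (6) and Arzelà–Ascoli, every subsequence has a further subsequence along which $\pi^N$ converges and $q^N$ converges uniformly to a continuous kernel $q$. Put $\Sigma=Gq$. At positive times, $m^N(x)\to m(x):=\mu(\Sigma(x,x))$. This follows from Lemma 7 in the balanced case and is trivial in the centered case.

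Given its marked clocks, the Gaussian neuron uses finitely many Gaussian coordinates, with variances bounded below. Lemma 5 and dominated convergence give
$$\mathsf E_a^{m^N,\Sigma^N,\pi^N}H\to\mathsf E_a^{m,\Sigma,\pi}H.$$
Truncating $y(x)y(x')$ at $B$ costs $O(1/B)$, both in the network, by (5), and for the Gaussian neuron. So (2) holds at rational sites, and everywhere by continuity.

It remains to prove uniqueness for independent clocks. Every solution of (2) has variances in $[c,C]$, by the same output bounds that gave (6). Hence the probability of a positive decision,
$$f_1(x)=F_a(m_a(x),\Sigma_a(x,x)),$$
lies in $[c,1-c]$.

**Inputs at distinct times are not too correlated.** Let $x=(t,\alpha)$ and $x'=(t',\alpha')$ with $t'<t$. Let $\mathcal G$ be generated by $X$, the initial values, and all marked clocks before $t'$. Then $Y(x')$ is $\mathcal G$-measurable.

On the event that clock $\alpha$ has not rung before $t'$, compare two possibilities in $[t',t)$:

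- the clock does not ring;
- it rings exactly once, and the decision changes the output.

The resulting values of $Y(x)$ differ by at least $c$. The first possibility has conditional probability at least $c$. The second, together with no earlier ring, has total probability at least $c(t-t')$, because $f_1\in[c,1-c]$. Therefore, for every real $\gamma$,
$$\mathsf E_b\bigl(Y(x)-\gamma Y(x')\bigr)^2\ge\mathsf E_b\operatorname{Var}(Y(x)\mid\mathcal G)\ge c(t-t').$$
Multiply by $G_{ab}$, sum over $b$, and minimize over $\gamma$. The correlation $\rho$ of $X(x)$ and $X(x')$ satisfies
$$1-\rho^2\ge c\,|t-t'|.\tag{15}$$

**Uniqueness.** Take two solutions. Let $\Delta_t$ be the largest difference of their covariances over sites with times at most $t$. Two distinct rings at $x,x'$ both give positive decisions with probability
$$f_2(x,x')=\iint\Phi_2\Bigl(\frac{m_a(x)-\xi}{\sqrt{\Sigma_a(x,x)}},\frac{m_a(x')-\xi'}{\sqrt{\Sigma_a(x',x')}};\rho\Bigr)\nu_a(d\xi)\,\nu_a(d\xi'),$$
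where $\Phi_2$ is the standard bivariate normal distribution function.

At fixed $\rho$, the integrand is Lipschitz in the means and variances, uniformly in $\xi,\xi'$. By Plackett's identity, $\partial_\rho\Phi_2$ is the bivariate normal density, which is at most $(2\pi\sqrt{1-\rho^2})^{-1}$. By (15), the two versions of $f_2(x,x')$ differ by at most $C|t-t'|^{-1/2}\Delta_{t\vee t'}$. The two versions of $f_1(x)$ differ by at most $C\Delta_t$.

Under both output rules, $Y(x)$ is a linear combination of the initial value and the earlier decisions. The coefficients are bounded and depend only on the ring times. Expand $Y(x)Y(x')$ and use the first two factorial moment measures of the Poisson clocks. This gives
$$\Delta_t\le C\int_0^t\Delta_s\,ds+C\int_0^t\!\!\int_0^t\frac{\Delta_{s\vee s'}}{\sqrt{|s-s'|}}\,ds\,ds'\le C\int_0^t\Delta_s\,ds.$$
By Gronwall's lemma, $\Delta_t=0$. Together with Lemma 7, this proves (a) and (b), for any number of copies with independent clocks.

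**Part (c).** Take $R$ copies with independent clocks and the same initial state. Given $J$, they are i.i.d. By uniqueness, their limiting covariance is invariant under permutations of the copies and consistent in $R$. It equals $\Sigma$ within a copy and a symmetric kernel $\tilde\Sigma$ between copies.

The kernels $\Sigma-\tilde\Sigma$ and $\Sigma+(R-1)\tilde\Sigma$ are positive semidefinite for every $R$. Hence so is $\tilde\Sigma$. We may therefore write $X^\alpha=m_a+\zeta+\zeta'_\alpha$, where $\zeta$ has covariance $\tilde\Sigma_a$ and the $\zeta'_\alpha$ are i.i.d. and independent of $\zeta$. The event that no clock rings shows that $\tilde\Sigma_a(t,t)>0$.

Put $V_l=\mathsf E_{a_l}[H_l\mid\zeta,Y(0)]$, and let $H_l^\alpha$ be $H_l$ evaluated in copy $\alpha$. For any set $A$ of copies, part (b) gives
$$\Bigl\langle\prod_{\alpha\in A}H_l^\alpha\Bigr\rangle_{a_l}\longrightarrow\mathsf E\,V_l^{|A|}\quad\text{a.s.}\tag{16}$$
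For disjoint sets $A_l$ of copies, it follows that
$$\mathbb E\prod_l\bigl(\mathbb E_JH_l(y_{i_l},u_{i_l})\bigr)^{|A_l|}=\mathbb E\prod_l\Bigl\langle\prod_{\alpha\in A_l}H_l^\alpha\Bigr\rangle_{a_l}\longrightarrow\prod_l\mathsf E\,V_l^{|A_l|}.$$
The variables are bounded, so this proves the joint convergence in law.

Now expand the expected square of the difference in (c). The two squares and the cross product all have the form $\mathbb E\prod_l\langle H_l^{\alpha_l}H_l^{\alpha'_l}\rangle_{a_l}$ with $\alpha_l\ne\alpha_l'$. By (16), each tends to $\prod_l\mathsf EV_l^2$. They cancel in the limit. ∎

## 7. Proof of Theorem 4(b) and (c)

By Proposition 2, condition (S) holds, so Lemma 7 applies. After time $t_0$, the limiting input has mean $\theta_a+z_a\sqrt{v_a^*}$ and variance $v_a^*$.

### The function $\Gamma$

Two balanced states at normalized Hamming distances $d=(d_E,d_I)$ have overlaps $r^*-d/2$. The corresponding Gaussian inputs have correlation $1-(Gd)_a/(2v_a^*)$. By Plackett's identity, $\Gamma_a(d)$ is the probability that they lead to different decisions.

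The map $\Gamma$ is continuous and increasing on $\mathcal B$, and locally Lipschitz away from $0$. Write $|d|=d_E+d_I$. Then
$$\Gamma_a(d)\asymp\sqrt{|d|},\qquad\Gamma_a(d)\le2r_a^*(1-r_a^*),\tag{17}$$
with equality only at correlation zero. Moreover, for $0<\kappa<1$,
$$\Gamma(\kappa d)\ge\psi(\kappa)\Gamma(d),\qquad\psi(\kappa):=\sqrt{\frac{\kappa}{2-\kappa}}>\kappa.\tag{18}$$
To see this, substitute $x=1-\rho\in(0,1]$. The integrand becomes $f(x)=e^{-z_a^2/(2-x)}/\sqrt{x(2-x)}$, and $f(\kappa x)\ge f(x)/\sqrt{\kappa(2-\kappa)}$.

We use (18) through Krasnoselskii's ratio argument for concave operators. For example, let $d,d'$ be nonzero fixed points of $\Gamma$, and let $\kappa\in(0,1]$ be the smallest of the ratios $d_a/d_a'$ and $d_a'/d_a$. Then (18) gives $\kappa\ge\psi(\kappa)$, so $\kappa=1$ and $d=d'$.

Iterating $\Gamma$ from $(\varepsilon,\varepsilon)$, with $\varepsilon$ small, gives an increasing sequence by (17). So the nonzero fixed point $d^*$ exists. By (17) we have $d_a^*<2r_a^*$, so the associated correlations are positive. Hence $0<d_a^*<2r_a^*(1-r_a^*)$.

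### Proof of (b)

By (17), the right side of (3) maps the function $\varepsilon(\ell\wedge1)$ to at least $c\sqrt\varepsilon\,(\ell\wedge1)$. It maps every $\mathcal B$-valued function to a $\mathcal B$-valued function bounded by $C(\ell\wedge1)$. Monotone iteration from $\varepsilon(\ell\wedge1)$ therefore gives a solution with $D_a^*(\ell)\asymp\ell\wedge1$. The ratio argument, with the infimum taken over $a$ and $\ell>0$, gives uniqueness.

As in Section 6, take a subsequential limit $q$ of $q^N$. Let
$$D(t,\ell)=2\bigl(r^*-q(t_0+t,t_0+t+\ell)\bigr)\in\mathcal B$$
be the limiting distance between times $t_0+t$ and $t_0+t+\ell$. Apply Theorem 1, and condition the Gaussian neuron on its last ring before each of these two times. By Lemma 7,
$$D_a(t,\ell)=\int_0^\ell\!\!\int_0^t\lambda_a^2e^{-\lambda_a(\ell-x+x')}\,\Gamma_a\bigl(D(t-x',x+x')\bigr)\,dx'\,dx+\mathcal R_a(t,\ell).\tag{19}$$

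The remainder comes from the event that there is no ring in $[t_0,t_0+t)$ and at least one in the following interval of length $\ell$. It satisfies
$$c\,e^{-\lambda_at}(\ell\wedge1)\le\mathcal R_a(t,\ell)\le C\,e^{-\lambda_at}(\ell\wedge1).\tag{20}$$
The upper bound is the probability of that event. For the lower bound, require also that there is no ring before $t_0$. The last decision then differs from $Y(0)$ with limiting probability at least $\min(r_a^*,1-r_a^*)$.

*The limit does not freeze.* Let $\varepsilon_T$ be the infimum of $D_a(t,\ell)/(\ell\wedge1)$ over $a$, $t\le T$ and $\ell>0$. It is positive by (20). By (17), (19) and (20), for $t\le T$,
$$\frac{D_a(t,\ell)}{\ell\wedge1}\ge c\sqrt{\varepsilon_T}\int_0^te^{-\lambda_ax'}\sqrt{x'\wedge1}\,dx'+c\,e^{-\lambda_at}\ge c'\min(1,\sqrt{\varepsilon_T}).$$
The constant $c'$ does not depend on $T$. Hence $\varepsilon_T\ge\min(c',c'^2)$, and $D_a(t,\ell)\asymp\ell\wedge1$ uniformly in $t$.

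*Convergence.* Let $\kappa(t)$ be the infimum of the ratios $D_a(t,\ell)/D_a^*(\ell)$ and their inverses. The infimum is over $a$, $\ell>0$, and all $\mathcal B$-valued $D$ satisfying (19) and (20). Then $\kappa:=\liminf_{t\to\infty}\kappa(t)$ lies in $(0,1]$.

Fix $0<\kappa'<\kappa$ and let $t$ be large. On the region $x'\le t/2$, (18) shows that each of the integrands in (3) and (19) is at least $\psi(\kappa')$ times the other. All remaining terms are $O(e^{-ct})(\ell\wedge1)$. So $\kappa\ge\psi(\kappa')$, and letting $\kappa'\uparrow\kappa$ gives $\kappa=1$.

Thus $D(t,\cdot)\to D^*$, uniformly over all subsequential limits. By bounded convergence this proves the double limit for the outputs. The statement about the inputs follows from Theorem 1, Lemma 7 and Lemma 5.

Finally, let $\kappa$ instead be the lower limit, as $\ell\to\infty$, of the smallest of the ratios $D_a^*(\ell)/d_a^*$ and their inverses. In (3), the region $x\ge\ell/2$ has mass $1-O(e^{-c\ell})$. Again $\kappa\ge\psi(\kappa)$, so $D^*(\ell)\to d^*$. ∎

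### Proof of (c)

**Step 1: the possible limits.** Apply the first step of Section 6 to the two copies, and condition on the last ring before $t$. Almost surely, every subsequential limit of $d^N$ satisfies
$$d_a(t)=\int_0^t\lambda_ae^{-\lambda_a(t-t')}\,\Gamma_a(d(t'))\,dt',$$
which is (4).

This system is cooperative and preserves $\mathcal B$. The comparison principle holds away from $0$. A solution that is nonzero at some time has both coordinates positive afterwards. Near $0$, (17) gives $\frac d{dt}|d|\asymp\sqrt{|d|}$. Hence the solutions started at $(\varepsilon,\varepsilon)$ decrease, as $\varepsilon\downarrow0$, to a solution $d^+$ with $|d^+(t)|\asymp t^2$ near $0$.

If $d,d'$ both solve (4) and are positive for $t>0$, comparison gives $d(t+\varepsilon)\ge d'(t)$ for all $\varepsilon>0$. So $d^+$ is unique and nondecreasing, and it converges to $d^*$.

The solutions of (4) are therefore exactly the delays $d^+((t-s)_+)$, $s\in[0,\infty]$. The uniform distance on $[0,T]$ from $d^N$ to this family tends to $0$. We must show that the delay is zero. For this we use neurons whose clocks have not yet rung, since their incoming weights have not been used.

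**Step 2: a neuron with an unused row.** Fix two states that differ at $n\le\varepsilon N$ neurons and both satisfy $|m^N|\le L$. Put $\Lambda=nK/N$. We claim that, for small $\varepsilon$ and large $N$, an excitatory neuron with an independent row of weights makes different decisions in the two states with probability at least
$$c\,\min(\Lambda,\sqrt\Lambda)/\sqrt K.\tag{21}$$

Write its two inputs as $U+Z^1$ and $U+Z^2$. Here $U$ is the centered contribution of the neurons that are active in both states. It is independent of $(Z^1,Z^2)$.

Each population has at least $cN$ such neurons. So $U$ is $K^{-1/2}$ times a combination of two independent centered binomials with variances of order $K$. Let $w=\min(w_{EE},w_{EI})$. Apply Chebyshev's inequality to one binomial, and the de Moivre–Laplace local limit theorem to the one with weight $w$. For each $L'$, this gives
$$\mathbb P(U\in Q)\ge c\,|Q|\tag{22}$$
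for every half-open interval $Q\subset[-L',L']$ of length $|Q|\ge w/\sqrt K$.

Next, with probability at least $c\min(\Lambda,1)$,
$$|Z^1-Z^2|\ge\max(w,c\sqrt\Lambda)/\sqrt K.\tag{23}$$
Indeed, $\sqrt K(Z^1-Z^2)$ is a sum of $n$ independent bounded terms, with variance of order $\Lambda$. If $\Lambda$ exceeds a large constant, (23) follows from the Berry–Esseen theorem. Otherwise, (23) holds when exactly one of the $n$ disagreeing neurons is connected to our neuron. This has probability $\Lambda(1-K/N)^{n-1}\ge c\Lambda$.

By Chebyshev's inequality, $|Z^1|,|Z^2|\le L+1$ except with probability $Cn/N$. Since $n/N\le\min(\varepsilon,\Lambda/K)$, this removes at most half of the probability in (23). The decisions differ when $\theta_E-U$ lies between $Z^1$ and $Z^2$. So (22) and (23) give (21).

**Step 3: growth of the damage.** Reveal the clocks as time passes, and reveal row $i$ of $J$ at the first ring of neuron $i$. Both copies are adapted to this filtration, and the unrevealed rows are independent of it.

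Let $n(t)$ be the number of disagreeing neurons. Stop when $n$ reaches $0$ or $\lceil\varepsilon N\rceil$. Stop also if $|m^N|>L$ in either copy, or if fewer than $cN$ excitatory neurons both agree initially and have not rung. For suitable $L$ and $c$, w.o.p. neither of these last two events occurs before time $1$, by Lemma 7 and Hoeffding's inequality.

Before stopping, (21) shows that $n$ increases by one at rate at least
$$b(n)=c\min(n\sqrt K,\sqrt{nN}).$$
It decreases by one at rate at most $Cn\le\gamma\,b(n)$, where $\gamma=C(K^{-1/2}+\sqrt\varepsilon)$. We may assume $\gamma\le1/4$. The stopped process $\gamma^{n(t)}$ is a supermartingale, so $n$ reaches $0$ with probability at most $\gamma$.

Now let
$$f(n)=\sum_{\max(n,1)\le j<\lceil\varepsilon N\rceil}\frac1{b(j)}.$$
Since $b(n)\le2b(n-1)$ for $n\ge2$, the drift of $f(n(t))$ before stopping is at most $-1+2\gamma\le-1/2$. The expected stopping time is therefore at most
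$$2f(n_0)\le C\Bigl(\frac{1+\log(N/n_0)}{\sqrt K}+\sqrt\varepsilon\Bigr).$$
By Markov's inequality, for each $t\in(0,1]$,
$$\limsup_{N\to\infty}\ \mathbb P\Bigl(\sup_{t'\le t}|d^N(t')|<\varepsilon\Bigr)\le C\sqrt\varepsilon\,(1+1/t).$$

Outside this event, any solution of (4) within $\varepsilon/2$ of $d^N$ has delay less than $t$. Let $N\to\infty$, then $\varepsilon\to0$, then $t\to0$. By Step 1, $d^N\to d^+$ in probability. ∎
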